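\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\conorm}{\mathfrak{m}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Equilibrium states away from tangencies]{Equilibrium states for partially hyperbolic attractors and diffeomorphisms away from tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a $C^1$-generic diffeomorphism away from homoclinic tangencies, in any dimension, every H\"older potential whose pressure exceeds its largest ergodic average has finitely many ergodic equilibrium states, all of them hyperbolic. The same holds for partially hyperbolic attractors whose center splits into one-dimensional bundles. For a fixed potential, and in particular for measures of maximal entropy, the conclusion holds on an open and dense set. The main step is a pressure gap for nonhyperbolic measures, which we create by a random perturbation at a small scale.
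\end{abstract}

\maketitle

\section{Introduction}

An \emph{equilibrium state} for a map $f$ and a continuous potential $\ph$ is an invariant probability measure that maximizes the \emph{free energy} $h_\mu(f)+\int\ph\,d\mu$. The supremum of the free energy is the \emph{pressure} $P(f,\ph)$. When $f$ is Axiom A and $\ph$ is H\"older, each basic set carries at most one equilibrium state \cite{Bow75}, so there are finitely many ergodic ones. One would like to know how much of this picture survives without uniform hyperbolicity.

Buzzi, Crovisier, and Sarig \cite{BCS} proved that a $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal entropy. On a surface, positive entropy forces a measure to be hyperbolic. In higher dimensions it does not, and the product of an Anosov map with the identity has infinitely many ergodic measures of maximal entropy.

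Many results in higher dimensions therefore assume an inequality that keeps the nonhyperbolic measures below the pressure. This is the role of the pressure gap in the criterion of Climenhaga and Thompson \cite{CT}. Fisher and Oliveira \cite{FO} verify that criterion for the attractors of Castro and Nascimento \cite{CN} under an explicit bound on the potential; see also \cite{CFT,PRV} for systems derived from Anosov. Mongez and Pacifico \cite{MP} assume that the stable and unstable entropies differ, and Mongez, Pacifico, and Poletti \cite{MPP} assume a lower bound on the center exponents. Results without such an inequality rely on special structure, such as compact center leaves \cite{RRTU,TY}, a step skew product \cite{DGR}, or an underlying Anosov flow \cite{BFT,CP}.

We show that the inequality need not be assumed, because it holds for typical systems. No transitivity, dynamical coherence, or closeness to a model is required.

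Let $M$ be a compact connected manifold of dimension $d\geq2$, possibly with boundary. We consider $C^1$ embeddings $f$ of $M$ into its interior, with attractor $\Lambda_f=\bigcap_{n\geq0}f^n(M)$. If $M$ is closed, these are the diffeomorphisms and $\Lambda_f=M$. Let $\SSS$ be the $C^1$-open set of those $f$ that satisfy one of the following conditions.
\begin{itemize}
\item[(T)] $M$ is closed and $f$ is \emph{away from tangencies}: it is not a $C^1$ limit of diffeomorphisms with a homoclinic tangency.
\item[(PH)] There is a dominated splitting $T_{\Lambda_f}M=E^s\oplus E_1\oplus\dots\oplus E_l\oplus E^u$, with $E^s$ uniformly contracted, $E^u$ uniformly expanded, and $\dim E_i=1$.
\end{itemize}
Write $\beta(f,\ph)=\max_\mu\int\ph\,d\mu$, where $\mu$ ranges over the invariant probability measures. We always have $P(f,\ph)\geq\beta(f,\ph)$. For $f\in\SSS$, the inequality is strict exactly when every equilibrium state has positive entropy. This is the case if $\sup\ph-\inf\ph<h_{\mathrm{top}}(f)$.

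\begin{theorem}\label{t.generic}
There is a residual set $\RRR\subset\SSS$ with the following property. If $f\in\RRR$ and $\ph$ is any H\"older potential with $P(f,\ph)>\beta(f,\ph)$, then the ergodic equilibrium states of $\ph$ form a nonempty finite set, and each of them is hyperbolic.
\end{theorem}

For a fixed potential the conclusion is robust, so it also applies to a $C^1$-dense set of smooth maps.

\begin{theorem}\label{t.open}
For every continuous $\ph$ there is an open and dense set $\OOO\subset\SSS$ such that each $f\in\OOO$ either has $P(f,\ph)=\beta(f,\ph)$, or admits $\chi>0$ with the following properties.
\begin{itemize}
\item No ergodic measure with $h_\nu(f)+\int\ph\,d\nu>P(f,\ph)-\chi$ has a Lyapunov exponent in $[-\chi,\chi]$.
\item If $\psi$ is H\"older and $\sup(\psi-\ph)-\inf(\psi-\ph)<\chi$, then the ergodic equilibrium states of $\psi$ form a nonempty finite set.
\end{itemize}
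\end{theorem}

The case $\ph=0$ gives a statement about all diffeomorphisms.

\begin{theorem}\label{t.mme}
Every diffeomorphism of a closed connected manifold can be $C^1$-approximated by one of the following:
\begin{itemize}
\item a diffeomorphism with a homoclinic tangency;
\item a Morse--Smale diffeomorphism;
\item a diffeomorphism with a $C^1$ neighborhood in which every map has positive entropy and a nonempty finite set of ergodic measures of maximal entropy, all hyperbolic.
\end{itemize}
\end{theorem}

On surfaces these conclusions are a consequence of the density of Axiom A away from tangencies \cite{PS}. In dimension at least three, $\SSS$ contains open sets of nonhyperbolic systems. To our knowledge the theorems are new even for partially hyperbolic diffeomorphisms of $3$-manifolds.

Finiteness cannot be replaced by uniqueness, even for transitive systems \cite{RRTU}. Some restriction such as (T) is needed, since there are open sets of diffeomorphisms in which the generic map has no measure of maximal entropy \cite{BCF}. Our perturbations are small only in the $C^1$ topology, and we do not prove $C^r$-density for $r>1$.

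The proof multiplies the center derivative by a random factor $1+\zeta$ of mean one, which oscillates at a very small scale. Since $\EE\sqrt{1+\zeta}<1$, orbits whose center derivative does not decay lose a definite amount of pressure. The amount depends on the $C^1$ size of the perturbation but not on its scale. We also show that, at a generic map, the total pressure cannot drop under $C^0$-small perturbations. Letting the scale tend to zero then gives the gap.

Several ideas come from earlier work. The use of Jensen's inequality is the mechanism behind Baxendale's theorem on random diffeomorphisms \cite{Bax} and the invariance principle \cite{AV}. Perturbing many branches independently is in the spirit of Tsujii \cite{Tsu}. The lower bound on pressure combines Katok's horseshoe construction \cite{Kat} with the choice of cubes in Ma\~n\'e's ergodic closing lemma \cite{Man}. The finiteness argument adapts Bowen's counting method \cite{Bow74} and the shadowing of Liao and Gan \cite{Gan}.

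Section \ref{s.background} collects the tools we use. Section \ref{s.lower} bounds the pressure from below, and Section \ref{s.random} constructs the random perturbation. Section \ref{s.finite} passes from hyperbolicity to finiteness. Section \ref{s.proofs} proves the theorems and ends with an example.

\section{Background}\label{s.background}

We write $S_n\ph$ for Birkhoff sums, $B_n(x,r)$ for Bowen balls, and $\conorm(A)=\|A^{-1}\|^{-1}$. The constant $D\geq1$ bounds the logarithms of the Lipschitz constants of all maps considered and of their inverses.

\subsection{Dominated splittings}

An invariant splitting $E\oplus F$ is \emph{$L$-dominated} if $\|Df^L|_{E(x)}\|\leq\frac12\conorm(Df^L|_{F(x)})$ at every point. We use the standard facts in \cite[Appendix B]{BDV}. In particular, such splittings are continuous, pass to limits of orbits and of maps, and persist on the maximal invariant set in a small neighborhood.

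Every $f\in\SSS$ has the following property.
\begin{itemize}
\item[(S)] There are $L\geq1$, $\lambda_0>0$, and a $C^1$ neighborhood $\UUU_0$ of $f$ such that the support of each ergodic measure $\nu$ of each $g\in\UUU_0$ has an $L$-dominated splitting $E^-\oplus E^c\oplus E^+$ with $\dim E^c\leq1$ and
$$\int\log\|Dg^{L}|_{E^-}\|\,d\nu\leq-\lambda_0L,\qquad \int\log\|Dg^{-L}|_{E^+}\|\,d\nu\leq-\lambda_0L.$$
\end{itemize}
Under (T) this is \cite[Proposition 3.4]{LVY}. Under (PH) it holds because domination separates consecutive center exponents by a uniform amount. Moreover, $f|_{\Lambda_f}$ is entropy expansive, by \cite{LVY} in the first case and \cite{DFPV} in the second. Hence every continuous potential has an ergodic equilibrium state.

\begin{lemma}\label{l.norm}
Let $E$ be a continuous invariant bundle over a compact invariant set. Suppose $a$ is continuous and $\|Df^n|_{E}\|\leq Ce^{S_na}$ for all $n\geq0$. Then for each $\eps>0$ there is a continuous Euclidean norm on $E$ in which $\log\|Df|_E\|\leq a+\eps$. The hypothesis holds for $a=\frac1N\log\|Df^N|_E\|$, for any $N$. The analogous statements hold for conorms.
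\end{lemma}

\begin{proof}
Take $|v|_*^2=\sum_{n\geq0}e^{-2S_n(a+\eps)}|Df^nv|^2$. For the second claim, cut an orbit into blocks of length $N$ in each of the $N$ possible ways and average.
\end{proof}

On $E\oplus F$ we use the maximum of the norms of the two components. For nearby points $x,y$, the \emph{secant} is $v=\exp_x^{-1}y$. It is \emph{$F$-type} if $|v^F|\geq|v^E|$, and \emph{$E$-type} otherwise. Suppose that near $x$ the derivative of a map is close to block diagonal, with norm at most $e^a$ on $E$ and conorm at least $e^b$ on $F$, where $a<b$. The mean value theorem gives the following \emph{secant principle}.
\begin{itemize}
\item An $F$-type secant is sent to an $F$-type secant, and its length is multiplied by at least $e^{b}$, up to a small error.
\item If the image secant is $E$-type, then so is the original one, and the length is multiplied by at most $e^{a}$, up to a small error.
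\end{itemize}

\subsection{Pressure}

\begin{lemma}\label{l.words}
Given $f$, $\ph$, and $\eps,\eps_0>0$, there are $\eta,C>0$ and finite sets $\WWW_n\subset M^n$ such that
$$\sum_{w\in\WWW_n}e^{\ph(w_0)+\dots+\ph(w_{n-1})}\leq Ce^{n(P(f,\ph)+\eps)}.$$
Moreover, every $\eta$-pseudo-orbit $(x_0,\dots,x_{n-1})$ of $f$ is termwise $\eps_0$-close to some $w\in\WWW_n$ and satisfies $\sum_i\ph(x_i)\leq n(\beta(f,\ph)+\eps)+C$.
\end{lemma}

\begin{proof}
Choose $n_0$ so that $S_{n_0}\ph\leq n_0(\beta(f,\ph)+\eps/2)$, and so that some $(n_0,\eps_0/2)$-spanning set $Y$ has $\sum_Ye^{S_{n_0}\ph}\leq e^{n_0(P(f,\ph)+\eps)}$. For small $\eta$, pseudo-orbits of length $n_0$ are as close as we like to true orbits. Concatenate the orbit segments of the points of $Y$.
\end{proof}

In particular, $\beta(\cdot,\ph)$ is upper semicontinuous in the $C^0$ topology.

\subsection{Closing and shadowing}

A \emph{cube} in a chart is a translated and rescaled copy $Q$ of $[-1,1]^d$. We write $sQ$ for the concentric cube that is $s$ times as large. The next result is Pugh's perturbation lemma \cite{PR}; see \cite[Chapter 3]{Cr13} for this form.

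\begin{lemma}\label{l.pugh}
Given a $C^1$ neighborhood $\UUU$ of $f$, a number $\eta>0$, and a nonperiodic point $x$, there are $N\geq1$ and a chart at $x$ with the following property. For every small cube $Q$ centered at $x$ and all $p,q\in Q$, some $f_1\in\UUU$ satisfies $f_1^N(p)=f^N(q)$ and equals $f$ outside $\bigcup_{k=0}^{N-1}f^k((1+\eta)Q)$.
\end{lemma}

\begin{lemma}\label{l.shadow}
Let $\kappa,B>0$ and $\gamma=e^{-B}(1-e^{-\kappa})$. Let $r_0,\dots,r_n>0$, and suppose that $c_k=\log(r_{k+1}/r_k)$ satisfies $|c_k|\leq B$. Let $L_k\colon E_k\oplus F_k\to E_{k+1}\oplus F_{k+1}$ be block diagonal linear maps with
$$\|L_k|_{E_k}\|\leq e^{c_k-\kappa},\qquad\conorm(L_k|_{F_k})\geq e^{c_k+\kappa}.$$
Let $G_k$ be continuous on $\{|v|\leq r_k\}$, with $|G_kv-L_kv|\leq\gamma r_k$. Then there are vectors $v_k$ with $|v_k|\leq r_k$ and $G_kv_k=v_{k+1}$ for $0\leq k<n$.
\end{lemma}

\begin{proof}
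Send $(v_k)$ to $(w_k)$, where $w_0^E=0$, $w_n^F=0$, and
$$w_{k+1}^E=(G_kv_k)^E,\qquad w_k^F=L_k^{-1}\big(v_{k+1}^F-(G_kv_k-L_kv_k)^F\big).$$
By the choice of $\gamma$, this map preserves the product of the balls. Apply Brouwer's fixed point theorem.
\end{proof}

\section{Lower bounds for the pressure}\label{s.lower}

A nonhyperbolic measure need not be approximated by horseshoes. We show that its free energy can nevertheless be made stable by a small perturbation.

\begin{proposition}\label{p.lower}
Let $f\in\SSS$, let $\mu$ be ergodic with entropy $h>0$, and let $\ph$ be continuous. For every $\eps'>0$ there is $f'$, arbitrarily $C^1$-close to $f$, such that
$$P(g,\ph)\geq h+\int\ph\,d\mu-\eps'$$
for every $g$ that is sufficiently $C^0$-close to $f'$.
\end{proposition}

\begin{proof}
By (S), $\supp\mu$ has a dominated splitting $E\oplus F$ with nonpositive exponents on $E$ and positive exponents on $F$. Both bundles are nontrivial by Ruelle's inequality. Fix a small $\delta>0$; the perturbation will have size $O(\delta)$. Let $\eps\ll\delta$. The constants $B_i$ below do not depend on $\eps$.

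Lemma \ref{l.norm} gives continuous functions $a,b$, bounded by $D+1$, and norms such that
$$\log\|Df|_E\|\leq a,\quad\log\conorm(Df|_F)\geq b,\quad b-a\geq\lambda,\quad\int a\,d\mu\leq\eps,\quad\int b\,d\mu\geq\lambda.$$
Here $\lambda>0$ is independent of $\eps$.

\smallskip\noindent\emph{Step 1: many first returns to a cube.}
Let $\tau_r(y)$ be the first $n\geq1$ with $d(f^ny,y)\leq r$. Then $\tau_r(y)/\log(1/r)\to\infty$ almost everywhere. Indeed, take a finite partition of positive entropy such that the $r$-neighborhood of its boundary has measure $O(r)$. By Borel--Cantelli there is $c>0$ such that, for almost every $y$ and small $r$, the ball $B(y,r)$ lies in one cylinder of length $\lfloor c\log(1/r)\rfloor$. Return times to cylinders grow exponentially in the length \cite{OW}.

Choose a set $G$ of positive measure on which this limit and the Birkhoff averages of $a,b,\ph$ converge uniformly. By \cite{BK}, we may also assume that for some $\eps_1>0$ and all large $n$,
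\begin{equation}\label{e.bk}
\mu(B_n(y,\eps_1))\leq e^{-n(h-\eps)}\quad\text{for all }y\in G.
\end{equation}

Fix $\eta$ with $(1+2\eta)^{d+1}<1.1$. Apply Lemma \ref{l.pugh} at a typical point of $G$, with the $\delta$-neighborhood of $f$. Cubes of radius $r$ about a typical point have measure at least a constant times $r^d$. Hence there are cubes $Q$ of arbitrarily small radius $r$ such that $Q'=(1+2\eta)Q$ satisfies
$$\mu(Q')\leq1.1\,\mu(Q),\qquad\mu(Q\cap G)\geq0.9\,\mu(Q),\qquad\mu(Q)\geq r^{d+1}.$$
The first return map to $Q'$ preserves $\mu|_{Q'}$. So the points of $Q\cap G$ whose first return to $Q'$ lies in $Q$ have measure at least $0.8\,\mu(Q)$. For some $n$, those with return time $n$ have measure at least $\mu(Q)/3n^2$. As $r\to0$ we have $n/\log(1/r)\to\infty$, so we may assume $r^{d+1}\geq e^{-\eps n}$. Put
$$m=\lceil5\eps n/\delta\rceil,\qquad\varrho=e^{-Dm-2\eps n},\qquad\varsigma=\varrho\,e^{-Dm-42\eps n}.$$
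Then $\varsigma\geq e^{-B_1\eps n}$. By the pigeonhole principle and \eqref{e.bk}, there is an $(n,\eps_1)$-separated set $Y$ of these points such that
$$\#Y\geq e^{n(h-B_2\eps)},\qquad\operatorname{diam}Y\leq\varsigma,\qquad\operatorname{diam}f^nY\leq\varsigma.$$

\smallskip\noindent\emph{Step 2: the perturbation.}
Fix $q\in Y$ and let $p=f^nq$. Take $f_1$ from Lemma \ref{l.pugh}. Let $p_k=f_1^kp$ for $k\leq N$, and $p_k=f^kq$ for $N\leq k\leq m$. With $\hat Q=(1+\eta)Q$, we have $p_k\in f^k\hat Q$.

If $y\in Y$, $k<m$, and $k<i<n$, then $d(f^iy,f^k\hat Q)>2\varrho$. Otherwise $f^{i-k}y$ would lie in $Q'$, since $\varrho e^{Dm}\ll r$. The sets $f^k\hat Q$ with $k<N$ are a definite distance apart. It follows that the balls $B(p_k,\varrho)$, $0\leq k<m$, are disjoint. It also follows that the balls $B(f^iy,\varrho)$, $m\leq i<n$, avoid them and avoid the set where $f_1\neq f$.

For $k<m$, work in the exponential charts at $f^kq$, translated so that $p_k$ is the origin. Let $L_k$ equal $e^{-\delta}Df(f^kq)$ on $E$ and $Df(f^kq)$ on $F$. On $B(p_k,\varrho)$ we have $\|Df_1-L_k\|=O(\delta)$. Interpolating with a bump function, we obtain $f'$ with $d_{C^1}(f',f)=O(\delta)$ that equals $L_k$ on $B(p_k,\varrho/2)$ and equals $f_1$ outside the balls $B(p_k,\varrho)$.

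\smallskip\noindent\emph{Step 3: concatenation.}
To $y\in Y$ associate the word $(p_0,\dots,p_{m-1},f^my,\dots,f^{n-1}y)$. Any concatenation of these words is a pseudo-orbit of $f'$ with jumps at most $\varsigma e^{Dm}$.

Along one word, let $a_k,b_k$ be the bounds on the logarithms of the norm on $E$ and the conorm on $F$. Thus $(a_k,b_k)$ is $(a-\delta,b)$ evaluated at $f^kq$ for $k<m$, and is $(a,b)$ evaluated at $f^ky$ afterwards. For large $n$ we have $\sum a_k\leq-2\eps n$ and $\sum b_k\geq\lambda n/2$.

Choose $s\in(0,1)$ so that the numbers $c_k=(1-s)a_k+sb_k$ sum to zero. Both $s$ and $1-s$ are bounded below independently of $n$ and $y$. So $a_k+\kappa\leq c_k\leq b_k-\kappa$ for some $\kappa>0$ that is also independent of $n$ and $y$. The partial sums of $(c_k)$ differ from a linear function of $k$ by at most $7\eps n$, and the total is zero. Hence they are at most $14\eps n$ in absolute value.

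Set $r_0=\varrho e^{-21\eps n}$ and $r_{k+1}=e^{c_k}r_k$. Then $r_n=r_0$ and $\varsigma e^{Dm}\ll r_k\ll\varrho$. For small $r$, the jumps, the changes of chart, and the nonlinearity of $f'$ contribute errors less than $\gamma r_k/2$. So Lemma \ref{l.shadow} applies to every concatenation and to every $g$ that is sufficiently $C^0$-close to $f'$.

Thus each sequence of $l$ words is $\varrho$-shadowed by a $g$-orbit. These orbits are $(ln,\eps_1/2)$-separated, and their Birkhoff sums are at least $ln(\int\ph\,d\mu-\eps)$. Hence $P(g,\ph)\geq h+\int\ph\,d\mu-(B_2+1)\eps$.
\end{proof}

\begin{corollary}\label{c.lsc}
There is a residual set $\RRR_0\subset\SSS$ such that, for all $f\in\RRR_0$ and all continuous $\ph$:
\begin{enumerate}[(a)]
\item $\beta(\cdot,\ph)$ is $C^1$-continuous at $f$;
\item if $P(f,\ph)>\beta(f,\ph)$, then $P(\cdot,\ph)$ is $C^0$-lower semicontinuous at $f$.
\end{enumerate}
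\end{corollary}

\begin{proof}
Let $P_*(f,\ph)$ be the lower limit of $P(g,\ph)$ as $g\to f$ in the $C^0$ topology. Both $P_*$ and $\beta$ are semicontinuous in $f$ and $1$-Lipschitz in $\ph$. Using a countable dense set of potentials, we find a residual set $\RRR_0$ at whose points both are $C^1$-continuous for every $\ph$. If $P(f,\ph)>\beta(f,\ph)$, then ergodic measures with nearly maximal free energy have positive entropy. For $f\in\RRR_0$, Proposition \ref{p.lower} then gives $P_*(f,\ph)\geq P(f,\ph)$.
\end{proof}

\section{Pressure estimates for nonhyperbolic measures}\label{s.random}

Let $\lambda_1(\nu)\leq\dots\leq\lambda_d(\nu)$ be the Lyapunov exponents of an ergodic measure $\nu$. Given $f$ and $\Delta>0$, put
$$\hat P(\ph)=\max\{P(f,\ph),\ \beta(f,\ph)+\Delta\}.$$

\begin{proposition}\label{p.gap}
Let $f\in\SSS$, $1\leq k\leq d$, and $B,\Delta>0$. For every small $\delta>0$ there is $c\in(0,\Delta/4)$ with the following property. Let $\Phi$ be a finite set of continuous potentials bounded by $B$, and let $\eta_0>0$. Then there is a nonempty $C^1$-open set of maps $g$, with $d_{C^1}(g,f)=O(\delta)$ and $d_{C^0}(g,f)<\eta_0$, for which
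$$h_\nu(g)+\int\ph\,d\nu\leq\hat P(\ph)-3c$$
whenever $\ph\in\Phi$ and $\nu$ is ergodic with $|\lambda_k(\nu)|\leq c$.
\end{proposition}

The essential point is that $c$ does not depend on $\eta_0$. If $k=1$ or $k=d$, Ruelle's inequality gives $h_\nu(g)\leq dc$, and the proposition follows from the upper semicontinuity of $\beta$. So assume $1<k<d$. We write the proof for one potential. The same random choice will work for all of $\Phi$.

\subsection{Admissible maps}

Consider the orbits in $\Lambda_g$ that have an $L$-dominated splitting with dimensions $(k-1,1,d-k)$. Choose a compact set $U$ that contains all of them for every $g$ that is $C^1$-close to $f$. We can do this so that the maximal $f$-invariant set $X\subset U$ has a dominated splitting $E^-\oplus E^c\oplus E^+$ with these dimensions.

By (S), an ergodic measure of $g$ with $|\lambda_k|<\lambda_0$ is supported in $U$. If $g$ is also $C^0$-close to $f$, the support lies in any prescribed neighborhood of $X$.

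Let $J^c=\log\|Df|_{E^c}\|$. By Lemma \ref{l.norm}, there are $\lambda\in(0,1)$ and a continuous metric over $X$, making the three bundles orthogonal, in which
$$\log\|Df|_{E^-}\|\leq J^c-3\lambda,\qquad\log\conorm(Df|_{E^+})\geq J^c+3\lambda.$$
Let $J^+=\log|\det Df|_{E^+}|$. Extend the bundles, the metric, and these functions continuously to a neighborhood of $X$. For secants we take $E=E^-\oplus E^c$ and $F=E^+$.

The parameters are chosen in the following order.
\begin{enumerate}[(1)]
\item First $\delta\ll\lambda$, and then constants $\theta,R,K,A,A',c_1,c$ that depend only on $f,\delta,B,\Delta$.
\item A small $\eps>0$.
\item Small neighborhoods $W_0\Subset W$ of $X$.
\item Small scales $\eps_0$ and $r_0=C_0\eps_0$, with $C_0$ a large constant depending only on $f$.
\item The number $\eta<\eta_0$ and the sets $\WWW_n$ of Lemma \ref{l.words}.
\item The scale $\rho\to0$ of the perturbation.
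\end{enumerate}
We write $o(1)$ for a quantity that can be made arbitrarily small by the choices (2)--(6). The letter $C$ denotes constants independent of $\rho$.

Call $g$ \emph{admissible}, with continuous \emph{stretch} $u\colon W\to[-\lambda/2,\lambda/2]$, if $d_{C^0}(g,f)<\eta$ and the following holds. At each $x\in W$, the matrix of $Dg(x)$ is within $\eps$ of the block diagonal part of $Df(x)$ with its center block multiplied by $e^{u(x)}$. Put $j=J^c+u$.

Admissible maps preserve cones of width $\sqrt\eps$ about $E^+$ and about $E^c\oplus E^+$. On planes in these cones, the logarithms of their Jacobians are $J^++o(1)$ and $J^++j+o(1)$, respectively. Consequently an ergodic measure supported in $W_0$ satisfies
\begin{equation}\label{e.exponent}
\lambda_k(\nu)=\int j\,d\nu+o(1).
\end{equation}
For a secant $v$ at $x$ of length $O(r_0)$, with image $v'$, the secant principle gives the following.
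\begin{itemize}
\item[(A1)] If $v$ is $F$-type, then so is $v'$, and $|v'|\geq e^{J^c(x)+2\lambda}|v|$.
\item[(A2)] If $v'$ is $E$-type, then so is $v$, and $|v'|\leq e^{J^c(x)+\lambda}|v|$.
\item[(A3)] In (A2), if $|v|$ is small in terms of the modulus of continuity of $u$, then $|v'|\leq e^{j(x)+o(1)}|v|$.
\end{itemize}
Likewise, within distance $O(r_0)$ of $x$, disks tangent to the cone about $E^+$ are expanded by at least $e^{J^c(x)+2\lambda}$. Let $\Gamma(x)$ be the image under $\exp_x$ of the ball of radius $r_0$ in $E^+(x)$.

\begin{lemma}\label{l.volume}
Let $g_0,\dots,g_{n-1}$ be admissible. Let $\mathcal T$ be the set of points whose orbit under this sequence stays in $W$ and within $3r_0$ of a given sequence of $n$ points. Then each of
$$\int_{\Gamma(x)\cap\mathcal T}e^{S_nJ^+},\qquad\int_{\mathcal T}e^{S_nJ^+}d\mathrm{vol},\qquad\int_{\mathcal T}e^{S_n(J^++j)}d\mathrm{vol}$$
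is at most $Ce^{o(1)n}$.
\end{lemma}

\begin{proof}
By (A1), all secants of the image of $\Gamma(x)\cap\mathcal T$ are $F$-type. This image is therefore a Lipschitz graph over a bounded subset of $E^+$, and it has bounded volume. The first bound follows by a change of variables. For the second, foliate a ball containing $\mathcal T$ by parallel flat disks. The third is proved in the same way with $E^c\oplus E^+$ in place of $E^+$.
\end{proof}

\subsection{The random perturbation}

Let $\{z_s\}$ be a maximal $\rho$-separated subset of $W$. We call the indices $s$ \emph{sites}. Let $\chi_s$ be a bump function with derivative $O(1/\rho)$, equal to $1$ on $B(z_s,\rho)$ and supported in $B(z_s,2\rho)$. These supports have bounded overlap. We say that a point \emph{uses} the site $s$ if it lies in $B(z_s,2\rho)$.

In the exponential chart at $z_s$, let $e_s$ be a unit vector in $E^c(z_s)$. Let $\ell_s$ be the linear form with $\ell_s(e_s)=1$ that vanishes on $E^-(z_s)\oplus E^+(z_s)$. Choose independent random parameters $t_s=(\vartheta_s,\tau_s)$, with $\vartheta_s$ uniform in $[0,2\pi]$ and $\tau_s$ uniform in the unit ball of $\RR^d$. Define
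$$\xi_t(x)=\sum_s\chi_s(x)\Big(\delta\rho^4\sin\big(\rho^{-4}\ell_s(x)+\vartheta_s\big)e_s+\rho^3\tau_s\Big),\qquad g_t(x)=f(\exp_x\xi_t(x)),$$
$$\zeta_t(x)=\delta\sum_s\chi_s(x)\cos\big(\rho^{-4}\ell_s(x)+\vartheta_s\big).$$
As $\rho\to0$, the derivative of $x\mapsto\exp_x\xi_t(x)$ equals $I+\zeta_t\pi^c$ up to an error tending to zero. Here $\pi^c$ is the projection onto $E^c$. So $d_{C^1}(g_t,f)=O(\delta)$, $d_{C^0}(g_t,f)=O(\rho^3)$, and $g_t$ is admissible with stretch $u=\log(1+\zeta_t)$. This stretch is $C\rho^{-4}$-Lipschitz.

We first consider the Markov chain in which all parameters are chosen afresh at every step. Write $\EE_z$ for the expectation when this chain starts at $z$.

\begin{lemma}\label{l.annealed}
For $z\in W$ and $n\geq1$,
$$\EE_z\Big[\mathbf 1_{\{\text{the path stays in }W\}}\,e^{S_n(\ph+J^++j/2)}\Big]\leq C\rho^{-3d}\,e^{n(\hat P-\delta^2/24+o(1))}.$$
\end{lemma}

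\begin{proof}
Fix the current point $x$. For each site used by $x$, put
$$\tau_s'=\tau_s+\delta\rho\sin\big(\rho^{-4}\ell_s(x)+\vartheta_s\big)e_s.$$
Then $\xi_t(x)=\rho^3\sum_s\chi_s(x)\tau_s'$. The law of $(\vartheta_s,\tau_s')$ is at most $(1+C\rho)$ times the law of an independent pair, with $\tau_s'$ uniform in the ball of radius $1+\rho$. At the cost of a factor $(1+C\rho)^{Cn}$, we may therefore assume that the phases $\vartheta_s$ are independent of the path. The path is then an orbit of the random maps
$$x\mapsto f\Big(\exp_x\rho^3\sum_s\chi_s(x)\tau_s'\Big),$$
which are admissible with stretch $0$.

Given the path, the values of $\zeta$ along it are independent. Each has mean zero and variance at least $\delta^2/2$. Since $\sqrt{1+\zeta}\leq1+\zeta/2-\zeta^2/12$ for $|\zeta|\leq1/2$, averaging over the phases replaces $e^{S_nj/2}$ by at most
$$e^{-n\delta^2/24}e^{S_nJ^c/2}\leq e^{-n\delta^2/24}\big(1+e^{S_nJ^c}\big).$$
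After one step, the position has density at most $C\rho^{-3d}$. Fix the maps used in the remaining steps, and cover their orbits by the tubes around the words of $\WWW_{n-1}$. Lemmas \ref{l.words} and \ref{l.volume} bound the remaining integral by $Ce^{n(\hat P+o(1))}$.
\end{proof}

\subsection{Estimates for a fixed perturbation}

Set $\theta=\delta^2/48$. Let $R$ be a large integer depending on $\theta$, specified in Section \ref{ss.end}. Let $K$ be large in terms of $\delta$, $B$, and $f$. Choose an integer $A$ with $\lambda A/2\geq D+7$, and let $A'=3(D+1)A$. Put
$$n=\lceil K\log(1/\rho)\rceil,\qquad\ell=\Big\lfloor\frac{\log(1/\rho)}{10D}\Big\rfloor,\qquad c_1=\min\Big\{\frac{\delta^2}{200},\frac{\Delta}{80DKR}\Big\}.$$
We consider the lengths $m\in\{n,2n,\dots,Rn\}$, and we write $T=Am$.

Let $x$ belong to a fixed $e^{-A'm}$-net of $W_0$ with at most $Ce^{dA'm}$ points, and let $w\in\WWW_T$. Define
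$$Z_t(m,x,w)=\int\exp\big(S_{T+m}J^+(y)+S_m\ph(g_t^Ty)\big)\,dy.$$
The integral is over those $y\in\Gamma(x)$ whose $g_t$-orbit stays in $W$ up to time $T+m$, stays within $r_0$ of $w$ for the first $T$ steps, and satisfies $S_mj(g_t^Ty)\geq-\theta m$.

\begin{lemma}\label{l.quenched}
For small $\rho$ there is $t$ such that $Z_t(m,x,w)\leq e^{m(\hat P-2c_1)}$ for all $m,x,w$.
\end{lemma}

\begin{proof}
Fix an integer $q$ independent of $\rho$. Write $Z_t^q$ as an integral over $y_1,\dots,y_q$, and reveal the parameters of the sites as these $q$ orbits use them, one orbit after another. The integrand of an orbit depends only on the sites it uses. The parameters not yet revealed remain independent and uniform.

Let $\Sigma$ be a set of at most $Cq(T+m)$ sites with prescribed parameters. We claim that the conditional expectation of $Z_t$ is at most $e^{m(\hat P-3c_1)}$. Call a time $i\in[T,T+m-3\ell)$ \emph{old} for the orbit $(x_i)$ of $y$ if $x_i$ uses a site in $\Sigma$ or a site used earlier by the same orbit.

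\smallskip\noindent\emph{Orbits with no old time.}
Between times $T$ and $T+m-3\ell$, such an orbit meets only unrevealed parameters. So this part of it is dominated by the Markov chain of Lemma \ref{l.annealed}. Bound the indicator of $\{S_mj\geq-\theta m\}$ by $e^{(S_mj+\theta m)/2}$, and bound the weights of the last $3\ell$ steps by their maximum. The first $T$ steps contribute $Ce^{o(1)T}$ by Lemma \ref{l.volume}.

For large $K$, the factor $\rho^{-3d}$ and the last $3\ell$ steps together cost at most $e^{\delta^2m/100}$. Since $\frac1{24}-\frac1{96}-\frac1{100}>\frac1{50}$, the total is at most $e^{m(\hat P-\delta^2/50+o(1))}$.

\smallskip\noindent\emph{Orbits with an old time $i$.}
Here the estimate holds for every $t$. We first show that the orbit contains a segment of length $\ell$, inside $[T,T+m)$, that copies a known segment to within $\eps_0$. Note that $e^{4D\ell}\leq\rho^{-2/5}$.
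\begin{itemize}
\item If $x_i$ uses a site $s\in\Sigma$, then the segment starting at time $i$ follows the $f$-orbit of $z_s$.
\item If $d(x_i,x_{i-p})\leq4\rho$ with $p\geq\ell$, then it follows the earlier segment starting at time $i-p$.
\item If $d(x_i,x_{i-p})\leq4\rho$ with $0<p<\ell$, take a multiple $p'\in[\ell,2\ell)$ of $p$. The segment starting at time $i+p'$ follows the one starting at time $i$.
\end{itemize}
The number of choices for the position and source of the copy is polynomial in $m$. Given these, we cover the orbits by tubes of radius $3r_0$, using $w$, one word of Lemma \ref{l.words} before the copy, and one after it. On the copy, the Birkhoff sum of $\ph$ is at most $\ell(\hat P-\Delta+\eps)+C$. By Lemma \ref{l.volume}, the total is at most $e^{m(\hat P+o(1))-\Delta\ell}$.

Since $\ell\geq m/(20DKR)$, both totals are at most $e^{m(\hat P-4c_1+o(1))}$. This proves the claim, and therefore $\EE Z_t^q\leq e^{qm(\hat P-3c_1)}$. By Markov's inequality, the desired bound fails for a given triple with probability at most $e^{-qc_1m}$. For each $m$ there are at most $e^{Cm}$ pairs $(x,w)$. Take $q$ large and sum over the triples.
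\end{proof}

Fix such a $t$, and let $u$ be the stretch of $g_t$. From now on, $g$ is any map in a sufficiently small $C^1$ neighborhood of $g_t$. In particular, $g$ is admissible with the same stretch $u$. We also require that $g$- and $g_t$-orbits of the same point stay $\rho^7$-close for $(A+1)Rn$ steps.

Call a time $i$ \emph{good} for a $g$-orbit $(x_l)$ if
$$j(x_{i-l})+\dots+j(x_{i-1})\geq-\theta l/2\quad\text{for all }l\geq1.$$
At a good time, the corresponding sums of $J^c+2\lambda$ are at least $\lambda l$. So disks tangent to the cone about $E^+$ contract exponentially when pulled back from that time, along this orbit or any orbit $O(r_0)$-close to it. In particular, the forward image of $\Gamma(x)$ along such an orbit contains a disk of radius $r_0/2$ at the good time.

\begin{lemma}\label{l.count}
Let $Y$ be a finite set of points whose full $g$-orbits lie in $W_0$. Suppose that:
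\begin{enumerate}[(i)]
\item any two of the orbits are $2\eps_0$-close at the times $0,\dots,T-1$;
\item each secant between points of $Y$ is $F$-type or shorter than $e^{-A'm}$;
\item the times $T$ and $T+m$ are good for every point of $Y$;
\item $g^TY$ is $(m,\eps_0)$-separated.
\end{enumerate}
Then $\sum_{y\in Y}e^{S_m\ph(g^Ty)}\leq e^{m(\hat P-c_1)}$.
\end{lemma}

\begin{proof}
We work with the $g_t$-orbits of the points of $Y$. They satisfy the same hypotheses up to negligible errors. Fix $y_0\in Y$, a net point $x$ within $e^{-A'm}$ of $y_0$, and a word $w\in\WWW_T$ that shadows $y_0$.

Let $y\in Y$. Since $T$ is good, transversality gives $y'\in\Gamma(x)$ whose orbit stays $O(\eps_0)$-close to that of $x$ up to time $T$, and such that the secant from $g_t^Ty$ to $g_t^Ty'$ lies in $E^-\oplus E^c$.

Put $\sigma=S_TJ^c(y_0)$. By (A1), both $d(x,y')$ and, in the $F$-type case, $d(y_0,y)$ are at most $Ce^{-\sigma-2\lambda T}$. Applying (A2) to the pair $y,y'$ gives
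$$d(g_t^Ty,g_t^Ty')\leq Ce^{\sigma+(\lambda+o(1))T}\big(e^{-\sigma-2\lambda T}+e^{-A'm}\big)\leq e^{-\lambda T/2}.$$
By the choice of $A$, the two orbits remain $\rho^7$-close for the next $m$ steps.

Since $T+m$ is good, there is a disk $\Gamma_y\subset\Gamma(x)$ around $y'$ that $g_t^{T+m}$ maps onto a disk of radius $\eps_0/C$. Its image at time $T+m-l$ has radius at most $\frac{\eps_0}4e^{-\lambda l/2}$. Because $u$ is bounded and $C\rho^{-4}$-Lipschitz, the sum $S_mj\circ g_t^T$ differs on $\Gamma_y$ from its value at $y$ by at most
$$O(\log(1/\rho))+o(1)m.$$
The implied constant depends only on $f$, so this is less than $\theta m/2$ for large $K$.

Thus $\Gamma_y$ lies in the domain of integration of $Z_t(m,x,w)$. By a change of variables, it contributes at least $e^{S_m\ph(g^Ty)-o(1)m}$. The disks $\Gamma_y$ are disjoint by (iv). Lemma \ref{l.quenched} completes the proof.
\end{proof}

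\subsection{Proof of Proposition \ref{p.gap}}\label{ss.end}

Let
$$c=\min\Big\{\frac{c_1}{20dR^2},\ \frac\theta8,\ \frac{\lambda_0}2,\ \frac\Delta5\Big\}.$$
Let $\nu$ be ergodic for $g$ with $|\lambda_k(\nu)|\leq c$. Its support lies in $W_0$, and $|\int j\,d\nu|\leq c+o(1)$ by \eqref{e.exponent}.

Let $H$ be the set of points for which time $0$ is good. Applying the maximal ergodic theorem to $j+\theta/2$ and $g^{-1}$, we get
$$\nu(H)\geq\frac{\theta}{4\sup(j+\theta/2)}.$$
We chose $R$, depending only on $\theta$ and $f$, so that the right side is at least $2/R$. By inclusion--exclusion, two of the sets $g^{-in}H$, $0\leq i\leq R$, intersect in measure at least $R^{-2}$. So $\nu(H\cap g^{-m}H)\geq R^{-2}$ for one of our lengths $m$.

Let $N$ be a large multiple of $m$, and cut $[0,N]$ into blocks $[im,(i+1)m]$. Call a block a \emph{gain block} for $x$ if $i\geq A$ and both of its endpoints are good. Fix a small $\kappa>0$. There are $r'>0$ and a set $X_0\subset\supp\nu$ of positive measure such that, uniformly on $X_0$ for large $N$:
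\begin{itemize}
\item there are at least $N/(2R^2m)$ gain blocks;
\item the Birkhoff averages of $j$ and $\ph$ converge;
\item $\nu(B_l(x,r'))\leq e^{-l(h_\nu(g)-\kappa)}$ for all large $l$.
\end{itemize}
The first item uses the ergodic theorem for $g^m$, and the last uses \cite{BK}.

We now assign a code to each point of $X_0$. First record its cell in a partition into $O(e^{3dcN})$ sets of diameter $e^{-3cN}$, and record its set of gain blocks. Then label the blocks in order, as follows.
\begin{itemize}
\item A block that is not a gain block receives a word of $\WWW_m$ that shadows it.
\item For a gain block starting at time $i$, consider all points of $X_0$ with the same code so far. Choose a maximal $(m,\eps_0)$-separated subset of their images at time $i$. Label the block by a point of this subset whose orbit shadows it.
\end{itemize}

Suppose two points have the same code up to time $i$. Their orbits are then $2\eps_0$-close before time $i$. If their secant at such a time is $E$-type, it was $E$-type at all earlier times. By (A3) and induction, its length is at most
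$$Ce^{-3cN}e^{(c+o(1))N}\leq e^{-cN}.$$
So for large $N$, Lemma \ref{l.count} applies to each gain block, with time shifted by $i-T$.

Give each code the weight $e^{S_N\ph}$, computed along its labels. Summing over the labels from the last block to the first, the total weight is at most
\begin{equation}\label{e.total}
Ce^{3dcN}\,2^{N/m}\,\big(Ce^{m(\hat P+\eps)}\big)^{N/m}\,e^{-c_1N/2R^2}\leq e^{N(\hat P-7dc+o(1))}.
\end{equation}

For the lower bound, take two points with the same complete code and a time $i\leq(1-\kappa)N$. If their secant at time $i$ is $E$-type, it is exponentially small in $N$, as we just saw. If it is $F$-type, then by (A1) it grows by at least $e^{\lambda\kappa N/2}$ before time $N$, so again it is exponentially small.

Hence the points with a given code lie in one Bowen ball of length $\lfloor(1-\kappa)N\rfloor$ and radius $r'$. There are therefore at least $C^{-1}\nu(X_0)e^{(1-\kappa)N(h_\nu(g)-\kappa)}$ codes. Each has weight at least $e^{N(\int\ph\,d\nu-o(1))}$. Comparing with \eqref{e.total} and letting $\kappa\to0$ gives
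$$h_\nu(g)+\int\ph\,d\nu\leq\hat P-7dc+o(1)\leq\hat P-3c.$$
\qed

\section{Finiteness of hyperbolic equilibrium states}\label{s.finite}

The maps we consider are only $C^1$, so we use a direct counting argument instead of symbolic dynamics.

\begin{proposition}\label{p.finite}
Let $f\in\SSS$, let $\ph$ be H\"older, and let $\chi>0$. Only finitely many ergodic equilibrium states have positive entropy and no exponent in $[-\chi,\chi]$.
\end{proposition}

\begin{proof}
Write $P=P(f,\ph)$, and fix the number of negative exponents. By (S), the measures in question with this index are all supported on one compact invariant set $X$ with a dominated splitting $E\oplus F$ of that index.

By (S) and Lemma \ref{l.norm}, there are $\kappa>0$, norms, and continuous functions $a,b$ on $X$ such that
$$\log\|Df|_E\|\leq a,\quad\log\conorm(Df|_F)\geq b,\quad b-a\geq4\kappa,$$
and such that all these measures satisfy $\int a\,d\mu<-2\kappa$ and $\int b\,d\mu>2\kappa$. Let
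$$H=\{x\in X: S_ka(x)\leq-2\kappa k\text{ and }S_kb(f^{-k}x)\geq2\kappa k\text{ for all }k\geq0\}.$$

\smallskip\noindent\emph{Step 1: $\mu(H)>0$.}
A typical orbit has a time $i_0$ at which the condition on $b$ holds. Let $i_1\geq i_0$ be the first time at which the partial sums of $a+2\kappa$, started at $i_0$, attain their maximum. The condition on $a$ holds at $i_1$. For $i_0\leq i<i_1$, the sum of $a+2\kappa$ over $[i,i_1)$ is positive, and hence so is the sum of $b-2\kappa$. So the condition on $b$ also holds at $i_1$.

\smallskip\noindent\emph{Step 2: shadowing.}
Fix small scales $r_1\ll r_2\ll r_3$. Suppose $x,f^nx\in H$ and $y\in B_n(x,2r_3)$. An $E$-type secant has been contracted since time $0$, and an $F$-type secant is expanded until time $n$. Hence
\begin{equation}\label{e.exp}
d(f^kx,f^ky)\leq Ce^{-\kappa\min(k,n-k)}\quad\text{for }0\leq k\leq n.
\end{equation}
The same holds if instead $x\in H$ and $f^ny\in H$, by the uniform continuity of $a$ and $b$. In particular, $|S_n\ph(x)-S_n\ph(y)|\leq C$.

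Cover $X$ by finitely many balls of radius $r_1$, and let $O$ be one of them. A \emph{loop} is an orbit segment $(x,n)$ with $x,f^nx\in H\cap O$. Along a loop, use the radii
$$r_2\max\big\{e^{S_k(a+\kappa)(x)},\ e^{-S_{n-k}(b-\kappa)(f^kx)}\big\},\qquad0\leq k\leq n.$$
They equal $r_2$ at both ends and are at most $r_2e^{-\kappa\min(k,n-k)}$. The increments of their logarithms lie between $a+\kappa$ and $b-\kappa$. By Lemma \ref{l.shadow}, every finite concatenation of loops is shadowed by an orbit at distance $O(r_2)$. Birkhoff sums of $\ph$ change by at most $C$ per loop.

By Step 1, it suffices to show that two distinct measures $\mu_1,\mu_2$ of our family cannot both charge $H\cap O$. Suppose they do. Choose a continuous $\psi$ with $\int\psi\,d\mu_1\neq\int\psi\,d\mu_2$. Choose $A_i\subset H\cap O$ with $\mu_i(A_i)>0$, on which the forward and backward Birkhoff averages of $\psi$ converge uniformly to $\int\psi\,d\mu_i$.

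Let $Y^i_n$ be a maximal $(n,r_3)$-separated subset of $A_i\cap f^{-n}A_i$, and put
$$Z^i_n=\sum_{y\in Y_n^i}e^{S_n\ph(y)-nP},\qquad Z^i(s)=\sum_{n\geq1}Z_n^ie^{-sn}.$$

\smallskip\noindent\emph{Step 3: $Z^i(s)\geq C^{-1}/s$ for small $s>0$.}
Drop the index $i$, and let $p=s/\mu(A)$. Mark each visit of an orbit to $A$ independently with probability $p$, and induce on the marked visits. The return time $n$ has mean $1/s$. By Abramov's formula, the induced system has entropy
$$\frac{h_\mu(f)}s+\frac{-p\log p-(1-p)\log(1-p)}p\geq\frac{h_\mu(f)}s+\log\frac1p.$$

Partition the induced system according to $n$ and to a point $y\in Y_n$ whose orbit $r_3$-shadows the segment. This partition has finite entropy. It is also generating. Indeed, the labels determine the marked times, and by \eqref{e.exp}, applied between distant marked times, they determine the orbit. So its entropy is at least the quantity above.

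Apply Jensen's inequality with the weights $S_n\ph(y)-(P+s)n$. Since $\mu$ is an equilibrium state,
$$\log Z(s)\geq\frac{h_\mu(f)}s+\log\frac1p+\frac1s\int\ph\,d\mu-C-\frac{P+s}s=\log\frac1p-C-1.$$

\smallskip\noindent\emph{Step 4: $Z^1(s)Z^2(s)\leq C/s$.}
Fix $N$, and consider pseudo-orbits made of a loop in $Y^1_k$ followed by a loop in $Y^2_{N-k}$. Suppose that two of them, with cuts at $k<k'$, are $r_3$-close at all times. On $[k,k')$, an initial segment of a point of $A_2$ then shadows a segment that ends in $A_1$. By \eqref{e.exp}, their averages of $\psi$ are close if $k'-k$ is large. This is impossible once $k'-k\geq n_1$, for some constant $n_1$.

So if $k$ is restricted to one residue class modulo $n_1$, these pseudo-orbits are $r_3$-separated. By Step 2, concatenating $q$ of them in all possible ways gives a $(qN,r_3/2)$-separated set of true orbits. Letting $q\to\infty$ and using the definition of pressure, we find that the sum of $Z_k^1Z^2_{N-k}$ over the class is at most $C$. Hence $\sum_kZ_k^1Z_{N-k}^2\leq Cn_1$ for every $N$. Multiplying by $e^{-sN}$ and summing over $N$ proves the claim.

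Steps 3 and 4 contradict each other as $s\to0$.
\end{proof}

\section{Proofs of Theorems \ref{t.generic}, \ref{t.open}, and \ref{t.mme}}\label{s.proofs}

We first combine the estimates of Sections \ref{s.lower} and \ref{s.random}.

\begin{proposition}\label{p.family}
Let $\KKK\subset C(M)$ be compact and let $\Delta>0$. There is an open and dense set $\OOO(\KKK,\Delta)\subset\SSS$ such that each $g$ in it admits $\chi>0$ with the following property. If $\ph\in\KKK$ and $P(g,\ph)\geq\beta(g,\ph)+3\Delta$, then no ergodic measure with free energy greater than $P(g,\ph)-\chi$ has an exponent in $[-\chi,\chi]$.
\end{proposition}

\begin{proof}
A finite intersection of open and dense sets is open and dense. So it suffices to treat one exponent $\lambda_k$, and to find a suitable open set arbitrarily near each $f\in\RRR_0$.

By Corollary \ref{c.lsc}(a) and the compactness of $\KKK$, for small $\delta$ every $g$ that is $O(\delta)$-close to $f$ satisfies $\beta(g,\cdot)\geq\beta(f,\cdot)-\Delta$ on $\KKK$. Take $c$ from Proposition \ref{p.gap}, and let $\Phi$ be a finite $c/2$-dense subset of $\KKK$. By Corollary \ref{c.lsc}(b), we can choose $\eta_0$ so that
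$$P(g,\ph')\geq P(f,\ph')-c$$
whenever $d_{C^0}(g,f)<\eta_0$, $\ph'\in\Phi$, and $P(f,\ph')>\beta(f,\ph')$.

Let $g$ belong to the open set given by Proposition \ref{p.gap}. Let $\ph$ be as in the statement, and choose $\ph'\in\Phi$ within $c/2$ of it. Then
$$P(g,\ph')\geq\beta(g,\ph')+2\Delta\geq\beta(f,\ph')+\Delta.$$
Together with the choice of $\eta_0$, this gives $P(g,\ph')\geq\hat P(\ph')-c$. So every ergodic $\nu$ with $|\lambda_k(\nu)|\leq c$ satisfies
$$h_\nu(g)+\int\ph\,d\nu\leq\hat P(\ph')-\tfrac52c\leq P(g,\ph)-c.$$
Take $\chi=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.generic}]
Let $\KKK_i$ be the compact set of potentials whose $(1/i)$-H\"older norm is at most $i$. Let $\RRR=\bigcap_{i,l}\OOO(\KKK_i,1/l)$. Suppose $f\in\RRR$ and $\ph$ is H\"older with $P(f,\ph)>\beta(f,\ph)$. By Proposition \ref{p.family}, the exponents of all ergodic equilibrium states avoid a fixed interval $[-\chi,\chi]$. These measures have positive entropy, so Proposition \ref{p.finite} applies. Existence was noted in Section \ref{s.background}.
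\end{proof}

\begin{proof}[Proof of Theorem \ref{t.open}]
Let $\mathcal V_l$ be the interior of the set of $g\in\SSS$ with $P(g,\ph)\geq\beta(g,\ph)+3/l$. By Proposition \ref{p.lower} and the upper semicontinuity of $\beta$, every $f\in\SSS$ with $P(f,\ph)>\beta(f,\ph)$ lies in the closure of $\mathcal V=\bigcup_l\mathcal V_l$. The set
$$\OOO=(\SSS\setminus\overline{\mathcal V})\cup\bigcup_l\big(\mathcal V_l\cap\OOO(\{\ph\},1/l)\big)$$
is open and dense. On the first part, $P(f,\ph)=\beta(f,\ph)$. On the second part, Proposition \ref{p.family} gives the first item of the theorem. Decrease $\chi$ so that $\chi<P(f,\ph)-\beta(f,\ph)$.

Let $\psi$ be as in the second item, and let $\nu$ be an ergodic equilibrium state for $\psi$. Then
$$h_\nu(f)+\int\ph\,d\nu\geq P(f,\psi)-\sup(\psi-\ph)>P(f,\ph)-\chi.$$
So $\nu$ has positive entropy and no exponent in $[-\chi,\chi]$. Proposition \ref{p.finite} applies to $\psi$.
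\end{proof}

\begin{proof}[Proof of Theorem \ref{t.mme}]
Suppose $f$ is approximated neither by diffeomorphisms with a tangency nor by Morse--Smale diffeomorphisms. Then $f\in\SSS$. Crovisier \cite{Cr10} proved that every diffeomorphism is $C^1$-approximated by a Morse--Smale diffeomorphism or by one with a transverse homoclinic intersection. Hence $f$ lies in the closure of an open subset of $\SSS$ on which the entropy is positive. Intersect this set with $\OOO$, and apply Theorem \ref{t.open} with $\ph=\psi=0$.
\end{proof}

\medskip
\noindent{\it Example.} The solenoid-like attractors in \cite[Section 5]{FO} lie over a linear expanding map of a torus that has been deformed along its weakest eigendirection. Suppose the deformation keeps that direction dominated by the others, and the fibers are contracted strongly enough. Then the attractor satisfies (PH) with one center bundle.

Let $\mathcal V$ be the connected component of the open set defined by (PH) that contains such an example. Its elements need not fiber over any base map, and their center may contract strongly on large regions. By Theorem \ref{t.generic}, a generic $f\in\mathcal V$ has finitely many ergodic equilibrium states for every H\"older potential with $P(f,\ph)>\beta(f,\ph)$. This includes every H\"older potential with $\sup\ph-\inf\ph<h_{\mathrm{top}}(f)$. Unlike \cite{FO}, this requires no bound on the size of the deformation, but it gives finiteness for generic maps rather than uniqueness for a given one.

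\end{document}
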